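\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{obse}[thm]{Observation}
\newtheorem{nota}[thm]{Notation}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\mon}{\mathfrak{C}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

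\title{The group configuration in NIP geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the group configuration theorem for all NIP theories in which algebraic closure has the exchange property: every group configuration comes from a type-definable group acting on a coset space. No topology and no canonical bases are involved. It follows that a non-trivial weakly one-based NIP geometric theory has an infinite type-definable group. We also show that both statements fail without NIP, even for $\omega$-categorical theories.
\end{abstract}

\pagestyle{plain}
\maketitle

\section{Introduction}

Geometric theories, where algebraic closure has exchange and $\exists^\infty$ is eliminated, provide a common dimension theory for strongly minimal sets, dense o-minimal structures, the $p$-adic field and algebraically closed valued fields. A basic problem is to decide when this dimension theory detects a group. For stable theories the answer is the group configuration theorem of Zilber and Hrushovski (\cite{Hr}, \cite[Chapter 5]{Pi}), which recognizes a group action from the dimensions of six tuples. Its proof forms germs of functions at a stationary type and codes them by canonical bases. Neither tool is available in a general geometric theory.

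The versions of the theorem known outside stability each supply a substitute. Hrushovski and Pillay \cite{HP} pass from a geometric field to its algebraic closure. Peterzil \cite{Pe} and, in the abelian case, Chernikov, Peterzil and Starchenko \cite{CPS} use the topology of an o-minimal structure. Wang \cite{Wa} assumes that the types involved are generically stable. In simple theories the constructions of \cite{BTW,dPKM} rest on amalgamation of types, and Hyttinen and Kangas \cite{HK} treat quasiminimal classes. To our knowledge there has been no version for arbitrary NIP geometric theories, where the types need not be generically stable and there need not be a definable topology.

The problem arises already in the linear case. Berenstein and Vassiliev \cite{BV12} introduced weak one-basedness as the notion of linearity for geometric theories. They showed that if $T$ is non-trivial, weakly one-based and $\omega$-categorical, then its theory of lovely pairs interprets an infinite vector space. This leaves open whether $T$ itself has a group. Groups have been found under topological hypotheses: in o-minimal structures \cite{PS}, in $C$-minimal structures \cite{Ma}, and most generally by Castle and Hasson \cite{CH}, for topologically $1$-based $t$-minimal structures with an independent neighborhood property.

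In their recent work on quasiminimal pregeometry structures \cite{BV26}, Berenstein and Vassiliev show that canonical bases can be avoided. They use independent conjugates instead, and they work over a dense-codense predicate, which supplies generic parameters without disturbing a given tuple. In this paper we also avoid canonical bases, and in the linear case we use one of their arguments to obtain a group configuration (Proposition \ref{linearconfig}). Our main result is the following; the terms are defined in section \ref{sec:prelim}.

\medskip
\noindent\textbf{Theorem \ref{main}.}
Let $T$ be an NIP theory in which $\acl$ has exchange, and let $(a,b,c,x,y,z)$ be a group configuration. Then, over independent parameters, there are a type-definable group $G$, a type-definable subgroup $H$, elements $g,h\in G$ and a coset $u\in G/H$ such that $a,b,c,x,y,z$ are interalgebraic with $g,h,hg,u,gu,hgu$ respectively.
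\medskip

The dimensions are arbitrary, $G$ need not be abelian, and elimination of $\exists^\infty$ is not required. For linear theories we obtain a positive and a negative answer.

\medskip
\noindent\textbf{Corollary \ref{linearNIP}.}
Every non-trivial weakly one-based NIP geometric theory has an infinite type-definable group.

\medskip
\noindent\textbf{Theorem \ref{nogroup}.}
There is an $\omega$-categorical, non-trivial, weakly one-based geometric theory $T_0$ with no infinite type-definable group in $T_0^{eq}$.
\medskip

Thus NIP cannot be removed from Theorem \ref{main}, and the passage to pairs in \cite{BV12} is necessary.

Several ingredients are adapted from earlier work. The first step of Proposition \ref{normal} is Hrushovski's reduction from algebraic to definable closure. Lemma \ref{nbhd} is a version of the independent neighborhood property of \cite{CH}; we derive it from NIP, by the alternation argument behind the honest definitions of Chernikov and Simon \cite{CS}. Our notion of an infinitesimal map, and Lemmas \ref{nosplit} and \ref{inf}, are modeled on Johnson's infinitesimals in dp-minimal and dp-finite fields \cite{Jo18,Jo21}, where the group is given in advance. The main new step is to define $G$ as the group of all infinitesimal symmetries of the configuration. The group law is then automatic, and the configuration serves to show that $G$ is type-definable and large enough.

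Section \ref{sec:prelim} fixes the conventions. Section \ref{sec:linear} deals with linearity and contains the example $T_0$. In section \ref{sec:normal} we put a configuration in normal form. In section \ref{sec:sym} we construct the group, and in section \ref{sec:main} we prove Theorem \ref{main}.

\section{Preliminaries: pregeometric theories}\label{sec:prelim}

Throughout, $T$ is a complete \emph{pregeometric} theory, that is, $\acl$ has exchange on the home sort. We work in a monster model $\mon$, and $\acl$ and $\dcl$ are taken in $T^{eq}$. Parameter sets are small, and definable means definable with parameters. For NIP we refer to \cite{Si}.

By a \emph{tuple} we mean an imaginary which is interalgebraic, over the base set in use, with a finite real tuple. Its dimension is that of the real tuple. The code of a finite set of tuples is again a tuple. We write $u\ind_C v$ if $\dim(u/Cv)=\dim(u/C)$.

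\begin{fact}\label{dim}
Dimension is additive, and $\ind$ satisfies symmetry, transitivity and extension. Moreover:
\begin{enumerate}
\item If $u\ind_C v$, then every t uple in $\acl(Cu)\cap\acl(Cv)$ lies in $\acl(C)$.
\item For $u$ realizing a fixed type over $B$, the condition $\dim(u/Bw)\geq d$ is type-definable in $(u,w)$.
\end{enumerate}
\end{fact}

Item (2) holds because $e\notin\acl(w)$ is the conjunction, over all $\varphi$ and $k$, of the negations of ``$\varphi(e,w)$, and $\varphi(-,w)$ has at most $k$ solutions''.

\begin{defn}\label{config}
Let $(a,b,c,x,y,z)$ be tuples. Call the triples $abc$, $axy$, $byz$, $cxz$ the \emph{lines}. We say that $(a,b,c,x,y,z)$ is a \emph{group configuration} over $B$ if the following hold over $B$:
\begin{enumerate}
\item[(G1)] $a,b,c$ have the same dimension $n\geq1$, and $x,y,z$ have the same dimension $m$.
\item[(G2)] Each of $a,b,c$ is algebraic over the other two. The tuples $x,y$ are interalgebraic over $a$, as are $y,z$ over $b$ and $x,z$ over $c$.
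\item[(G3)] Any three of the six tuples which do not form a line are independent.
\item[(G4)] If $(x_lz_l)_{l<\omega}$ are realizations of $\tp(xz/Bc)$ independent over $Bc$, then $c\in\acl(B(x_lz_l)_{l<\omega})$.
\end{enumerate}
The configuration is \emph{principal} if on every line each tuple is algebraic over the other two. In that case (G4) is automatic.
\end{defn}

In a stable theory (G4) is the usual minimality condition, namely that $c$ is algebraic over the canonical base of $xz$ over $Bc$.

\begin{obse}\label{modify}
A \emph{modification} of a configuration consists in enlarging $B$ by a set independent from the configuration, or in replacing its tuples by interalgebraic ones. Modifications preserve (G1)--(G4) and principality. For (G4) under a replacement, lift the given realizations to conjugates of the old triple $cxz$, and pass to an infinite subfamily on which the conjugate of $c$ is constant.
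\end{obse}

\section{Linearity in geometric structures}\label{sec:linear}

\begin{defn}[\cite{BV12}]
The theory $T$ is \emph{weakly one-based} if for every real tuple $\vec a$ and real set $B$ there is $\vec a'\equiv_B\vec a$ with $\vec a'\ind_B\vec a$ and $\vec a\ind_{\vec a'}B$. It is \emph{non-trivial} if over some set there is a \emph{triangle}: three non-algebraic, pairwise independent real elements, each algebraic over the other two.
\end{defn}

In \cite{BV12,BV26} weak one-basedness is shown to be equivalent to modularity of the localization at a dense-codense predicate. The next proof is the part of that argument which we need; the element $c'$ is the one that would be taken in the predicate.

\begin{prop}\label{linearconfig}
If $T$ is non-trivial and weakly one-based, then it has a principal group configuration of real elements.
\end{prop}

\begin{proof}
Let $a,b,c$ be a triangle over $B$. Take $xy\equiv_{Ba}bc$ with $xy\ind_{Ba}bc$. The five elements have dimension $3$ over $B$, and $x\in\acl(Bbyc)$. Choose $c'z\equiv_{Bby}cx$ with $c'z\ind_{Bby}cx$ and $cx\ind_{c'z}Bby$. Then $c'$ is independent from the five elements over $B$. Put $B'=Bc'$. We have $z\in\acl(B'by)$ and $x\in\acl(B'cz)$. By exchange, $z\in\acl(B'cx)\setminus\acl(B')$.

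If $z\in\acl(B's)$ with $s\in\{a,b,c,y\}$, then $x\in\acl(B'cs)$, which is false. If $z\in\acl(B'x)$, then $x\in\acl(B'z)\subseteq\acl(B'by)$, which is also false. So over $B'$ the six elements are pairwise independent, and each of the four lines has dimension $2$. Any two lines together have dimension $3$. A triple which is not a line has two elements on one line and the third on another line, which meets the first in a further element. If the triple were dependent, these two lines together would have dimension $2$. So (G3) holds.
\end{proof}

We now show that such a configuration need not come from a group. The space $V$ below is an integer-valued variant of the universal metric groups of \cite{Ni}.

\begin{example}\label{T0}
A \emph{norm} on an $\mathbb F_2$-vector space is a function $\|\cdot\|$ into $\mathbb N$ which vanishes only at $0$ and satisfies $\|u+v\|\leq\|u\|+\|v\|$. Finite normed spaces $U_1,U_2$ with a common subspace $A$ have a \emph{free amalgam} $U_1\oplus_AU_2$, with norm
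\[
\|v\|=\min\{\|u_1\|+\|u_2\| : v=u_1+u_2,\ u_i\in U_i\}.
\]
So the finite normed spaces have a Fra\"{\i}ss\'e limit $V$. Let $X=\{v\in V:\|v\|=1\}$, and let $T_0$ be the theory of $X$ with a predicate for each orbit of $\Aut(V)$ on each $X^k$.

On the span of $k$ elements of $X$ the norm is at most $k$. Hence there are finitely many orbits on $X^k$, so $T_0$ is $\omega$-categorical and its types are the orbits. By free amalgamation, the real algebraic closure of a set is the intersection of its span with $X$. Thus $T_0$ is geometric, and dimension is linear rank. A plane whose three non-zero vectors have norm $1$ gives a triangle.

Let $\vec a$ have length $k$, and take any $\vec a'\equiv_B\vec a$ with $\vec a'\ind_B\vec a$. Let $L$ be the space of linear forms $\ell$ with $\ell(\vec a)\in\spa(B)$. For $\ell\in L$ we have $\ell(\vec a)=\ell(\vec a')$. Therefore
\[
\dim(\vec a/\vec a')\leq k-\dim L=\dim(\vec a/B)=\dim(\vec a/B\vec a'),
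\]
and $T_0$ is weakly one-based.
\end{example}

\begin{lem}\label{zigzag}
Let $U,U'$ be finite subspaces of $V$ and $A=U\cap U'$. If an imaginary $e$ of $X$ is fixed by $\Aut(V/U)$ and by $\Aut(V/U')$, then it is fixed by $\Aut(V/A)$.
\end{lem}

\begin{proof}
Put $U_0=U$ and $U_1=U'$. Let $U_{j+1}$ be the image of $U_{j-1}$ under an element of $\Aut(V/U_j)$, chosen so that $U_j+U_{j+1}$ and $U_0+\dots+U_j$ are freely amalgamated over $U_j$. By induction, $U_j\cap U_{j+1}=A$ and $e$ is fixed by each $\Aut(V/U_j)$. Also, for $u_0\in U_0$ and $u_r\in U_r$,
\[
\|u_0+u_r\|=\min\Big\{\sum_{j<r}\|u_j+u_{j+1}\| : u_j\in U_j \text{ for } 0<j<r\Big\}.
\]
If no $u_j$ lies in $A$, the sum is at least $r$. If some $u_j$ lies in $A$, it is at least $\min_{v\in A}(\|u_0+v\|+\|v+u_r\|)$. So for large even $r$, the space $U_r$ is freely amalgamated with $U$ over $A$. It is the image of $U$ under an automorphism fixing $A$ pointwise and fixing $e$.

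By homogeneity, it follows that every $\rho\in\Aut(V/A)$ for which $\rho U$ is freely amalgamated with $U$ over $A$ fixes $e$. Given any $\sigma\in\Aut(V/A)$, choose $\rho\in\Aut(V/A)$ with $\rho U$ freely amalgamated with $U+\sigma U$ over $A$. Then both $\rho$ and $\sigma^{-1}\rho$ fix $e$, and so does $\sigma$.
\end{proof}

\begin{thm}\label{nogroup}
The theory $T_0$ is $\omega$-categorical, geometric, non-trivial and weakly one-based, and there is no infinite type-definable group in $T_0^{eq}$.
\end{thm}

\begin{proof}
Only the last statement remains. Suppose there is such a group in a sort $X^k/E$, and let $N=k^2+1$. Applying compactness to the $N$-fold product, we get an infinite definable set $Y\subseteq X^k/E$ and a definable function $f:Y^N\to X^k/E$ which is injective in each variable. We may assume that they are defined over a finite subset of the countable model $X$. Let $A$ be its span.

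Choose $\vec u\in X^k$ whose class lies in $Y$ and is not fixed by $\Aut(V/A)$. Take conjugates $\vec u_1,\dots,\vec u_N$ of $\vec u$ over $A$ such that the spaces $U_i=A+\spa(\vec u_i)$ are freely amalgamated over $A$. Let $e_i$ be the class of $\vec u_i$, and let $\vec v\in X^k$ represent $f(e_1,\dots,e_N)$.

A vector in $\spa(\vec v)\cap\sum_iU_i$ has norm at most $k$. By freeness, it has a non-zero component in at most $k$ of the summands of $\bigoplus_iU_i/A$. A basis of this intersection therefore involves at most $k^2$ indices. For any other index $i$, the space $U'=\spa(\vec v)+\sum_{j\neq i}U_j$ satisfies $U_i\cap U'=A$. Now $e_i$ is fixed by $\Aut(V/U_i)$. It is also fixed by $\Aut(V/U')$, since $f$ is injective in the $i$-th variable. This contradicts Lemma \ref{zigzag}.
\end{proof}

\section{Normal configurations}\label{sec:normal}

From now on $T$ is pregeometric and NIP.

In a dense-codense pair, density lets us realize inside the predicate $P$ a generic type over a tuple $u$, while codensity allows $u$ to stay independent from $P$. The next proof builds, by an alternation argument, a set resembling a small part of such a predicate.

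\begin{lem}\label{nbhd}
Let $u\ind_Bv$, and let $\varphi$ be a formula over $B$ true of $(u,v)$. There is $P\supseteq B$ with $uv\ind_BP$ such that $\varphi(u',v')$ holds whenever $u'\equiv_Pu$, $v'\equiv_Pv$ and $u'\ind_Pv'$.
\end{lem}

\begin{proof}
Let $I$ be an infinite sequence of realizations of $\tp(v/Bu)$, independent over $Bu$. Then $u\ind_BI$. Let $\mathfrak q$ be the global limit type of $I$ along a non-principal ultrafilter. It extends $\tp(v/Bu)$ and is $BI$-invariant. A finite tuple depends over $B$ on only finitely many members of $I$. So for every $C$, the realizations of $\mathfrak q|BC$ are independent from $C$ over $B$.

Put $P_i=BIv_0\dots v_{i-1}$. We try to choose $v_i\models\mathfrak q|P_i$ with $v_i\ind_BP_iu$, so that $\varphi(u,v_i)$ holds exactly when $i$ is even. For even $i$ this can always be done, by realizing $\mathfrak q|P_iu$. An infinite sequence of this kind would be indiscernible, so by NIP the construction stops at some odd $i$. Let $P=P_i$. Then $u\ind_BP$, and every realization of $\mathfrak q|P$ which is independent from $u$ over $P$ satisfies $\varphi(u,-)$. After moving $P$ by an automorphism over $Bu$, we may assume that $v\models\mathfrak q|Pu$. The lemma follows on conjugating $u'$ to $u$ over $P$.
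\end{proof}

The conclusion of the lemma persists when $P$ is enlarged by a set independent from $uv$.

\begin{nota}
Given a configuration over $B$, let $p_a,p_b,p_y$ be the types of $a,b,y$ over $B$. The letter $s$ stands for one of the three coordinates $a,b,y$, and $t$ for the pair formed by the other two. Suppose that $c=\mathsf c(a,b)$, $x=\mathsf x(a,y)$ and $z=\mathsf z(b,y)$ for $B$-definable partial functions $\mathsf c,\mathsf x,\mathsf z$. We then write $\Phi(a,b,y)$ for the triple of these values, and $F(s,t)$ for the pair of those which involve $s$. By (G2),
\begin{equation}\label{algF}
s\in\acl(B,t,F(s,t)).
\end{equation}
\end{nota}

\begin{prop}\label{normal}
After modifications, every group configuration has the following properties.
\begin{enumerate}
\item[(N1)] $c\in\dcl(Bab)$, $x\in\dcl(Bay)$ and $z\in\dcl(Bby)$.
\item[(N2)] Any independent realizations of $p_a,p_b,p_y$ have the same type over $B$ as $(a,b,y)$.
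\item[(N3)] For each coordinate there is a $B$-definable function $R$ such that
\[
R(t_1,t_2,F(s,t_1),F(s,t_2))=s
\]
whenever $s,t_1,t_2$ are independent over $B$ and realize the corresponding types.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} Suppose that $u\in\acl(Bv)\cap\acl(Bv')$ and $v\ind_{Bu}v'$. By Fact \ref{dim}, all conjugates of $u$ over $Bvv'$ lie in $\acl(Bu)$. So the finite set $\tilde u$ of these conjugates lies in $\dcl(Bvv')$ and is interalgebraic with $u$. We use this three times, each time for the current configuration.

Take $b'c'z'\equiv_{Baxy}bcz$, independent from the configuration over $Baxy$. By (G3) we have $ay\ind_{Bx}c'z'$, so we obtain $\tilde x\in\dcl(Bayc'z')$. Add $b'$ to $B$, and replace $a,y,x$ by $ac',yz',\tilde x$. This is a modification, and now $x\in\dcl(Bay)$. Symmetrically, using a conjugate of $acx$ over $Bbyz$, we enlarge $b,y$ and replace $z$ to get $z\in\dcl(Bby)$.

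Finally take conjugates $x_ly_lz_l$ of $xyz$ over $Babc$, independent from each other and from the configuration over $Babc$. By (G4), $c\in\acl(B\vec x\vec z)$ for finitely many of them, and $ab\ind_{Bc}\vec x\vec z$. We obtain $\tilde c\in\dcl(Bab\vec x\vec z)$. Add $\vec y$ to $B$, and replace $a,b,c$ by $a\vec x,b\vec z,\tilde c$. Since $a,b,y$ have only been enlarged, (N1) holds.

\textbf{Step 2.} For each coordinate $s$, each tuple $s'\in\acl(Bs)$ and each formula in $\tp(ss't/B)$, apply Lemma \ref{nbhd} with $u=ss'$ and $v=t$, enlarging $B$ each time. Repeat the whole process $\omega$ times. Over the resulting base we have:
\begin{itemize}
\item[$(*)$] for every tuple $s'\in\acl(Bs)$, all realizations of $\tp(t/B)$ independent from $s$ have the same type over $Bss'$.
\end{itemize}
Let $a',b',y'$ be independent realizations of $p_a,p_b,p_y$. Choose $a''$ with $a''y'\equiv_Bay$ and $a''\ind_{By'}b'$. By $(*)$ for the coordinate $b$, we get $b'y'\equiv_Bby$. Then $(*)$ for the coordinate $a$ gives (N2).

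\textbf{Step 3.} For two realizations $s,s'$ of the type of a coordinate, write $s\approx s'$ if they are interalgebraic over $B$ and $F(s,t)=F(s',t)$ for some realization $t$ of the complementary type which is independent from $s$. By $(*)$ the equality then holds for every such $t$, so $\approx$ is an equivalence relation. If $s'\approx s$, then by (N2) $s'$ is conjugate to $s$ over $B,t,F(s,t)$. So by \eqref{algF} the classes are finite. The class of $s$ is thus a tuple in $\dcl(Bs)$, interalgebraic with $s$.

Replace $a,b,y$ by their classes. The value of $\Phi$ does not change when the coordinates are replaced, one at a time, by equivalent ones. So (N1) still holds. So do $(*)$ and (N2), and $\approx$ has become equality.

Suppose that $(s,t_1,t_2)$ and $(s',t_1,t_2)$ are both independent, and $F(s,t_i)=F(s',t_i)$ for $i=1,2$. By \eqref{algF},
\[
s'\in\acl(Bst_1)\cap\acl(Bst_2).
\]
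Hence $s'\in\acl(Bs)$, so $s'\approx s$ and $s'=s$. The relation in (N3) is therefore a type-definable function. By compactness it is the restriction of a definable one.
\end{proof}

We fix a configuration satisfying (N1)--(N3), and a small $(|B|+|T|)^+$-saturated model $M\supseteq B$. Let $\Pi=p_a\times p_b\times p_y$. The next lemma says that a ``multiplication table'' for the configuration forgets $n$ dimensions.

\begin{lem}\label{table}
Let $\tau_i=(a_i,b_i,y_i)$, $i\in I$, be realizations of $\Pi$ of dimension $2n+m$ over $M$, independent over $M$, and let $1\in I$. Let $\cT$ be the set of all
\[
c_{ij}=\mathsf c(a_i,b_j),\qquad x_{il}=\mathsf x(a_i,y_l),\qquad z_{jl}=\mathsf z(b_j,y_l).
\]
Then $a_1\ind_M\cT$.
\end{lem}

\begin{proof}
By (N2), $(a_i,b_j,c_{ij},x_{il},y_l,z_{jl})$ is a conjugate of the configuration. Working over $B$, we get $z_{jl}\in\acl(c_{1j}x_{1l})$ and $x_{il}\in\acl(c_{i1}z_{1l})$. So
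\[
x_{il},z_{jl}\in\acl(c_{11}c_{1j}c_{i1}x_{1l}).
\]
Apply this to infinitely many new independent realizations $y'_l$ of $p_y$, with associated values $x'_{il},z'_{jl}$. By (G4), $c_{ij}$ is algebraic over $c_{11}c_{1j}c_{i1}(x'_{1l})_l$. The $x'_{1l}$ are independent from all the $a_i$ and $b_j$, so $c_{ij}\in\acl(c_{11}c_{1j}c_{i1})$.

Thus $\cT$ is algebraic over the family consisting of the $c_{1j}$, the $c_{i1}$ with $i\neq1$, and the $x_{1l}$. Restrict the indices to a finite $J\ni1$. Together with $a_1$, this family is interalgebraic with $(\tau_i)_{i\in J}$, and the dimensions of its members add up to $|J|(2n+m)$. So $a_1$ and the members of the family are independent over $M$.
\end{proof}

\section{Typical points and infinitesimal symmetries}\label{sec:sym}

\subsection{Typical points}

Let $\Sigma$ be the product of some of $p_a,p_b,p_y$, and let $d$ be the sum of their dimensions. All parameter sets in this section contain $M$.

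\begin{defn}
A point of $\Sigma$ is \emph{generic} over $C$ if it has dimension $d$ over $C$. A type-definable subset of $\Sigma$ is \emph{large} if it contains a point generic over its parameters. A \emph{cell} is a large set which is the intersection of $\Sigma$ with an $M$-definable set. A definable set $D$ is \emph{dense} if $D\cap Z$ is large for every cell $Z$. We write $Z\subseteq^*D$ if $Z\setminus D$ is not large.
\end{defn}

By extension, largeness does not depend on the choice of parameters. By Fact \ref{dim}(2) and compactness, it is preserved by small directed intersections, and it is a type-definable condition on the parameters of the set. So density is an $M$-type-definable condition on the parameters of $D$.

\begin{lem}\label{nosplit}
For every definable set $D$, each cell $Z$ contains a cell $Z'$ with $Z'\subseteq^*D$ or $Z'\subseteq^*\neg D$.
\end{lem}

\begin{proof}
Let $D$ be defined by $\varphi(-,e)$, and suppose that both $D$ and $\neg D$ meet every subcell of $Z$ in a large set. By saturation choose $e_1,e_2,\dots\in M$ such that $e_{k+1}$ has the same type as $e$ over $B$, the parameters of $Z$, and $e_1,\dots,e_k$. By induction on $k$, the formulas $\varphi(-,e_i)$ with $i\leq k$ cut $Z$ into $2^k$ cells. This contradicts NIP.
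\end{proof}

If $D$ is dense, then every cell has a subcell $Z'\subseteq^*D$. Consequently the dense sets are closed under finite intersections.

\begin{defn}
A point of $\Sigma$ is \emph{typical} over $C$ if it lies in every dense $C$-definable set. Points $\tau_1,\tau_2,\dots$ are \emph{successively typical} over $C$ if each is typical over $C$ together with the earlier ones.
\end{defn}

By compactness, every cell contains points typical over $C$. Such points are generic over $C$, because the complement of a definable set which is not large is dense. It follows that a $C$-definable set is dense if and only if it contains all points typical over $C$. We will also use the following immediate consequence of the definition:
\begin{itemize}
\item[$(\dagger)$] a $C$-type-definable set which meets every cell in a large set contains all points typical over $C$.
\end{itemize}

\begin{lem}\label{fubini}
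Let $\Sigma=\Sigma_1\times\Sigma_2$. If $u\in\Sigma_1$ and $v\in\Sigma_2$ are successively typical over $C$, then $(u,v)$ is typical over $C$. Conversely, if $(u,v)$ is typical over $C$, then so is $u$.
\end{lem}

\begin{proof}
Let $D$ be a $C$-definable dense subset of $\Sigma$, and let $Z_2$ be a cell of $\Sigma_2$. The set of $u'$ such that $D_{u'}\cap Z_2$ is large is $C$-type-definable. It meets every cell $Z_1$ in a large set, since $D\cap(Z_1\times Z_2)$ is large. By $(\dagger)$ it contains $u$. So $D_u$ is dense, and it contains $v$.

For the converse, let $D$ be dense in $\Sigma_1$ and let $Z$ be a cell of $\Sigma$. The set of $u'$ with $Z_{u'}$ large is a directed intersection of cells, so $D$ meets it in a large set. Hence $(D\times\Sigma_2)\cap Z$ is large. Thus $D\times\Sigma_2$ is dense.
\end{proof}

\begin{defn}
A definable partial injection $\gamma$ is \emph{infinitesimal} on $\Sigma$ if $Z\cap\gamma^{-1}(Z)$ is large for every cell $Z$.
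\end{defn}

This condition is $M$-type-definable in the parameters of $\gamma$, and it passes to $\gamma^{-1}$.

\begin{lem}\label{inf}
Let $\gamma$ be a $C$-definable partial injection. Then $\gamma$ is infinitesimal if and only if, for every $\tau$ typical over $C$, the point $\gamma\tau$ is defined and $\gamma\tau\equiv_C\tau$.
\end{lem}

\begin{proof}
The second condition implies the first, since every cell contains a typical point. Conversely, let $\gamma$ be infinitesimal and let $D$ be $C$-definable. We show that the set
\[
E=\{\tau\in\operatorname{dom}\gamma:\ \tau\in D\leftrightarrow\gamma\tau\in D\}
\]
is dense. By Lemma \ref{nosplit} it suffices to consider a cell $Z$ with $Z\subseteq^*D$ or $Z\subseteq^*\neg D$. Take $\tau\in Z\cap\gamma^{-1}(Z)$ generic over $C$. Then $\gamma\tau$ is also a point of $Z$ generic over $C$, so $\tau\in E$.
\end{proof}

The lemma applies to every $C$ over which $\gamma$ is defined. In particular, infinitesimal maps send typical points to typical points, and they are closed under composition.

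\subsection{The group}

\begin{defn}
A \emph{symmetry} is a triple $\gamma=(\gamma_a,\gamma_b,\gamma_y)$ of definable partial injections, acting coordinatewise, such that $\gamma$ is infinitesimal on $\Pi$ and the set $\{\tau:\Phi(\gamma\tau)=\Phi(\tau)\}$ is dense. Two symmetries are \emph{equivalent} if they agree on a dense set. Let $G$ be the set of equivalence classes.
\end{defn}

By Lemma \ref{inf}, composition makes $G$ a group. By Lemma \ref{fubini}, a $C$-definable symmetry also preserves the type over $C$ of a typical point of any subproduct of $\Pi$. Moreover,
\begin{equation}\label{keepF}
F(\gamma s,\gamma t)=F(s,t)
\end{equation}
whenever $s,t$ are successively typical over $C$, in either order.

Let $w=(\tau_1,\tau_2,\tau_1',\tau_2')$ be four points of $\Pi$. For each coordinate, let $t_i,t_i'$ be the complementary parts of $\tau_i,\tau'_i$. Define a partial injection $\gamma_w$ coordinatewise, by declaring that $\gamma_ws=s'$ if
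\[
s'=R(t_1',t_2',F(s,t_1),F(s,t_2))\quad\text{and}\quad s=R(t_1,t_2,F(s',t_1'),F(s',t_2')).
\]

\begin{lem}\label{rep}
Let $\gamma$ be a $C$-definable symmetry, and let $\tau_1,\tau_2$ be successively typical over $C$. Put $w=(\tau_1,\tau_2,\gamma\tau_1,\gamma\tau_2)$. Then $\gamma_w$ agrees with $\gamma$ on a dense set, and so it is a symmetry equivalent to $\gamma$.
\end{lem}

\begin{proof}
Let $s$ be a coordinate of a point typical over $C\tau_1\tau_2$. By Lemma \ref{fubini} and \eqref{keepF}, $F(\gamma s,\gamma t_i)=F(s,t_i)$ for $i=1,2$. The triple $s,t_1,t_2$ is independent, and so is its image under $\gamma$. By (N3), $\gamma_ws=\gamma s$.
\end{proof}

\begin{prop}\label{typedef}
The group $G$ is type-definable over $M$ in $T^{eq}$.
\end{prop}

\begin{proof}
The set $W$ of those $w$ for which $\gamma_w$ is a symmetry is $M$-type-definable. By Lemma \ref{rep} it represents all of $G$. Equivalence and the graph of multiplication are type-definable on $W$, since they say that certain sets are dense.

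We claim that if $\gamma_w$ and $\gamma_{w'}$ are not equivalent, then the complement of the set $D$ on which they agree is dense. Otherwise there is a cell $Z\subseteq^*D$. Choose $\tau_1,\tau_2\in Z$ successively typical over $Mww'$. They are generic, so they lie in $D$. By Lemma \ref{rep}, $\gamma_w$ and $\gamma_{w'}$ are then equivalent to the same symmetry, a contradiction.

So both equivalence and its negation are type-definable on $W$. By compactness, equivalence is the restriction of a definable equivalence relation on a definable superset of $W$. Hence $G$ is a type-definable set of imaginaries.
\end{proof}

We say that a realization $s$ of $p_a$, $p_b$ or $p_y$ is \emph{typical for} $g\in G$ if it is typical over a set over which some symmetry $\gamma$ representing $g$ is defined. We then write $gs=\gamma s$.

\begin{lem}\label{action}
Let $s$ be typical for $g$.
\begin{enumerate}
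\item The tuple $gs$ does not depend on $\gamma$, and $gs\in\dcl(M,g,s)$.
\item If $s$ realizes $p_a$ or $p_b$, or if the configuration is principal, then $g\in\acl(M,s,gs)$.
\item For each $y_0\models p_y$ there is an $My_0$-type-definable subgroup $H\leq G$ with the following property. Whenever $y_0$ is typical for $g$, the coset $gH$ is interdefinable with $gy_0$ over $My_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma,\gamma'$ be two such representatives. Choose $t_1,t_2$ successively typical over $s$ and the parameters of both. Then $\gamma t_i=\gamma't_i$, and by \eqref{keepF},
\[
F(\gamma s,\gamma t_i)=F(s,t_i)=F(\gamma's,\gamma t_i).
\]
By (N3), $\gamma s=\gamma's$. It follows that $gs$ is fixed by $\Aut(\mon/Mgs)$, where $g$ and $s$ are fixed separately.

(2) In these cases (G2), or principality, gives $t\in\acl(B,s,F(s,t))$. Let $g_i$, $i<|M|^+$, be conjugates of $g$ over $M,s,gs$, and let $\gamma_i$ be the corresponding conjugates of $\gamma$. Choose $\tau_j=(s_j,t_j)$, $j=1,2$, successively typical over $s$ and all the parameters. From $F(gs,\gamma_it_j)=F(s,t_j)$ we get $\gamma_it_j\in\acl(M,s,gs,t_j)$. From $F(\gamma_is_j,\gamma_it_j)=F(s_j,t_j)$ and \eqref{algF} we then get $\gamma_i\tau_j\in\acl(M,s,gs,\tau_j)$. So two of the $\gamma_i$ agree on $\tau_1$ and $\tau_2$. By Lemma \ref{rep} they are equivalent. Hence $g$ has boundedly many conjugates, and so finitely many.

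(3) Let $H$ be the set of $k\in G$ such that $F(y_0,kt)=F(y_0,t)$ for a dense set of $t\in p_a\times p_b$. It is type-definable over $My_0$, and it is a subgroup because symmetries preserve typical points. Suppose that $y_0$ is typical for $g$ and for $g'$. For $t$ typical over all the data, \eqref{keepF} gives $F(y_0,g^{-1}t)=F(gy_0,t)$, and likewise for $g'$. So $g^{-1}g'\in H$ if and only if $F(gy_0,t)=F(g'y_0,t)$ for all such $t$. By (N3) this is equivalent to $gy_0=g'y_0$. Apply this to the conjugates $g'$ of $g$ over $My_0$.
\end{proof}

By (1) and (2), every element of $G$ becomes interalgebraic with a tuple of dimension at most $n$ once a typical point is named.

\section{Groups and geometry in NIP theories}\label{sec:main}

So far $G$ might be trivial. We now obtain symmetries by taking an independent conjugate over a table.

\begin{lem}\label{exist}
There is $w$ such that $\gamma_w$ is a symmetry and $\gamma_ws\ind_Ms$ for every realization $s$ of $p_a$, $p_b$ or $p_y$ which is typical over $Mw$.
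\end{lem}

\begin{proof}
Choose a family $(\tau_i)_{i\in I}$ as in Lemma \ref{table}, with $1,2\in I$, such that every cell of $\Pi$ contains some $\tau_i$ with $i\neq1,2$. Write $\bar\tau$ for the family and $\cT$ for its table. By Lemma \ref{table} and extension, there is $\sigma\in\Aut(\mon/M\cT)$ with $\sigma a_1\ind_M\bar\tau$. Put
\[
w=(\tau_1,\tau_2,\sigma\tau_1,\sigma\tau_2).
\]

Let $i\neq1,2$. For each coordinate $s$ of $\tau_i$, the entries of $F(s,t_1)$ and $F(s,t_2)$ belong to $\cT$, so $\sigma$ fixes them. By (N3), $\gamma_w\tau_i=\sigma\tau_i$. This point lies in the same cells as $\tau_i$, and $\Phi(\sigma\tau_i)=\Phi(\tau_i)$.

Working over $M$, for every $j$ we have
\begin{equation}\label{chain}
\sigma b_j\in\acl(\sigma a_1,c_{1j}),\qquad
\sigma y_j\in\acl(\sigma a_1,x_{1j}),\qquad
\sigma a_j\in\acl(\sigma b_1,c_{j1}).
\end{equation}
Hence $w\in\acl(M,\tau_1,\tau_2,\sigma a_1)$, and $\tau_i$ is generic over $Mw$. Since every cell contains such a $\tau_i$, the map $\gamma_w$ is a symmetry.

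The first inclusion in \eqref{chain} gives $\sigma b_j\ind_{Mc_{1j}}\bar\tau$. Also $\sigma b_j\ind_Mc_{1j}$, since $\sigma$ fixes $c_{1j}$. So $\sigma b_j\ind_M\bar\tau$. The other two inclusions show in the same way that $\sigma y_j\ind_M\bar\tau$ and $\sigma a_j\ind_M\bar\tau$.

Consider the set of $\tau\in\Pi$ such that $\gamma_w\tau\in\Pi$ and each coordinate of $\gamma_w\tau$ has full dimension over $M\tau$. It is type-definable over $Mw$, and it contains every $\tau_i$ with $i\neq1,2$. By $(\dagger)$ it contains all points typical over $Mw$. By Lemma \ref{fubini}, a typical $s$ is a coordinate of such a point.
\end{proof}

\begin{thm}\label{main}
Let $T$ be an NIP pregeometric theory, and let $(a,b,c,x,y,z)$ be a group configuration over $B$. Then there are
\begin{itemize}
\item a set $C\supseteq B$ with $abcxyz\ind_BC$,
\item a $C$-type-definable group $G$ in $T^{eq}$ and a $C$-type-definable subgroup $H$,
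\item elements $g,h\in G$ and a coset $u\in G/H$,
\end{itemize}
such that $a,b,c,x,y,z$ are interalgebraic over $C$ with $g,h,hg,u,gu,hgu$ respectively. The three cosets are interdefinable over $C$ with tuples. If the configuration is principal, we may take $H=\{1\}$.
\end{thm}

\begin{proof}
By Proposition \ref{normal} we may assume (N1)--(N3). Let $M$ and $G$ be as above, and let $w$ be given by Lemma \ref{exist}. Take conjugates $w_1,w_2,w_3$ of $w$ over $M$ which are independent over $M$, and let $g_1,g_2,g_3\in G$ be the corresponding elements. Choose $a_0,b_0,y_0$ successively typical over $Mw_1w_2w_3$, and put $C=Ma_0b_0y_0$. Let
\[
a'=g_1a_0,\qquad b'=g_2b_0,\qquad y'=g_3y_0 .
\]
The tuples $w_1,w_2,w_3,a_0,b_0,y_0$ are independent over $M$. By Lemma \ref{exist}, $a'b'y'$ therefore has dimension $2n+m$ over $C$. By (N2), $a'b'y'\equiv_Baby$. After an automorphism over $B$ we may assume that $a'b'y'=aby$. Then the configuration is independent from $C$ over $B$.

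If one of $a_0,b_0,y_0$ is moved by a word in $g_1,g_2,g_3$, the three remain successively typical. Since symmetries preserve $\Phi$ at typical points, we get
\begin{align*}
c&=\mathsf c(g_1a_0,g_2b_0)=\mathsf c(g_2^{-1}g_1a_0,\,b_0),\\
x&=\mathsf x(g_1a_0,g_3y_0)=\mathsf x(a_0,\,g_1^{-1}g_3y_0),\\
z&=\mathsf z(g_2b_0,g_3y_0)=\mathsf z(b_0,\,g_2^{-1}g_3y_0).
\end{align*}
By (G2), the tuples $c,x,z$ are interalgebraic over $C$ with $g_2^{-1}g_1a_0$, $g_1^{-1}g_3y_0$ and $g_2^{-1}g_3y_0$ respectively. Let $H$ be given by Lemma \ref{action}(3). By that lemma, $a,b,c,x,y,z$ are interalgebraic over $C$ with
\[
g_1,\quad g_2^{-1},\quad g_2^{-1}g_1,\quad g_1^{-1}g_3H,\quad g_3H,\quad g_2^{-1}g_3H .
\]
So we take $g=g_1$, $h=g_2^{-1}$ and $u=g_1^{-1}g_3H$. In the principal case Lemma \ref{action}(2) applies to $y_0$ as well, and $H$ may be replaced by $\{1\}$.
\end{proof}

\begin{cor}\label{linearNIP}
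Let $T$ be a non-trivial weakly one-based NIP theory which is geometric, or just pregeometric. Then there is an infinite type-definable group $G$ in $T^{eq}$. Over suitable parameters, there are $g,h\in G$ such that $g,h,hg$ are interalgebraic with the three elements of a triangle.
\end{cor}

\begin{proof}
Combine Proposition \ref{linearconfig} and Theorem \ref{main}.
\end{proof}

The theory $T_0$ of Example \ref{T0} has a principal group configuration, by Proposition \ref{linearconfig}. So by Theorem \ref{nogroup}, NIP cannot be omitted from either of the last two results. We close with two questions that our argument does not answer.

\begin{ques}
Can the subgroup $H$ in Theorem \ref{main} always be chosen relatively definable in $G$?
\end{ques}

\begin{ques}
NIP was used only in Lemmas \ref{nbhd} and \ref{nosplit}, and both fail in the random graph. Does a group configuration in an $\mathrm{NTP}_2$ geometric theory nevertheless come from a hyperdefinable group?
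\end{ques}

\end{document}
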